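\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}
\def\G{{\Gamma}}
\def\w{{\omega}}
\def\wtilde{{\widetilde{\omega}}}

\newcommand\CH{\operatorname{CH}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Pf{\operatorname{Pf}}
\newcommand\id{\operatorname{id}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{problem}[equation]{Problem}

\begin{document}

\title[Modified Diagonals of Surfaces]
{Infinitesimal Invariants and the Modified Diagonals of Surfaces in $\P^3$}
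\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\section{Introduction}

The $m$th modified diagonal $\G^m(X,o)$ of a smooth projective variety $X$ is
the cycle on $X^m$ swept out by the exterior powers $(x-o)^{\times m}$ as $x$
moves in $X$. Here $o$ is a fixed $0$-cycle of degree $1$. These cycles were
introduced for curves by Gross and Schoen \cite{gross-schoen} and in general by
O'Grady \cite{ogrady}. Voisin \cite{voisin:modified} proved that $\G^m(X,o)$
vanishes in the rational Chow group when $m$ is large. The first $m$ for which
this happens measures the complexity of the intersection product on $X$. For
example, the theorem of Beauville and Voisin \cite{bv} on the small diagonal of
a K3 surface says that $\G^3$ vanishes for a suitable $o$.

In this paper we compute this number for a very general surface $X$ in $\P^3$ of
any degree $d\ge 4$. Let $h$ be the hyperplane class and take $o=h^2/d$. Our
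main result, Theorem~\ref{thm:main}, is that
$$
\G^m(X,o)=0 \quad\Longleftrightarrow\quad m\ge d-1,
$$
and that for $m\le d-2$ no non-zero multiple of $\G^m(X,o)$ is even
algebraically equivalent to zero. It follows that, for a very general point $x$
of $X$, the first exterior power of $x-o$ to vanish is the $(d-2)$nd. It also
follows that $\G^3,\dots,\G^{d-2}$ have infinite order in the Griffiths groups
of the powers of $X$, although all intermediate jacobians of these varieties
are zero.

The analogous problem for plane curves is solved. Modulo algebraic equivalence,
$\G^m$ vanishes on a very general plane curve of degree $d$ exactly when $m\ge
d$. The vanishing is due to Colombo and van Geemen \cite{cvg}, and the
non-vanishing to Voisin \cite{voisin:infinitesimal}, following work of Ikeda
\cite{ikeda}.\footnote{These results are phrased in terms of the Beauville
components of the curve in its jacobian. For the translation, see
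\cite[\S4.1]{voisin:modified}.} For hypersurfaces of dimension $n$ and degree
$d\ge n+2$, Fu \cite{fu}, extending work of Voisin \cite{voisin:k3}, found a
decomposition of the small diagonal of $X^{d+1-n}$. The vanishing half of our
theorem is essentially the case $n=2$ of his result; we include a short proof.
His work leaves open whether the small diagonal already decomposes on a lower
power of $X$. The closest result in this direction that we know concerns $m=3$
and $d\ge 7$, and is due to Fu, Laterveer and Vial \cite{flv}. We are not aware
of an earlier non-vanishing theorem for these surfaces with $m\ge 4$. The new
part of our theorem is the non-vanishing for all $m\le d-2$.

For a family of curves, $\G^3$ defines a normal function, which can be shown to
have infinite order by differentiating it \cite{collino-pirola}. In our
situation there is no normal function, but its infinitesimal invariant has a
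higher analogue. We compute this analogue on the cyclic surfaces
$w^d=g(x_1,x_2,x_3)$. A general ternary form $A$ of degree $d-4$ defines a
holomorphic $2$-form on such a surface. There are $2d-8$ directions in moduli
along which this form extends, to first order, to a $2$-form $\wtilde$ on the
total space of the family. The invariant of $\G^{d-2}$ is essentially the top
exterior power of $\wtilde$, so the point is to prove that $\wtilde$ is
non-degenerate. This turns out to be a statement about Pfaffians. The $2d-8$
directions are the sections of a rank $2$ Ulrich bundle on the plane curve
$A=0$, and the relevant block of $\wtilde$ is, up to an invertible constant
matrix, the inverse of the matrix of linear forms that presents this bundle.

\bigskip

\noindent{\it Guide to the paper:} The problem is stated, and the vanishing is
proved, in Section~\ref{sec:problem}. Section~\ref{sec:invariants} sets up the
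infinitesimal invariants and Section~\ref{sec:pfaffians} contains the
commutative algebra; these two sections are independent of each other. They are
combined in Sections~\ref{sec:form} and~\ref{sec:solution}. The Hodge theory
that we use can be found in \cite{voisin:book}. We do not solve the
corresponding problem for hypersurfaces of dimension $\ge 3$; see
Section~\ref{sec:higher}.

\section{Notation and Conventions}

We work over $\C$. Chow groups have rational coefficients, and $\sim$ denotes
algebraic equivalence, also with rational coefficients. A property holds for a
{\em very general} member of a family if it holds outside a countable union of
proper closed subvarieties of the base. Powers and products of families over a
base $B$ are fibered over $B$.

Throughout, $d\ge 4$ and $e=d-4$. Set $S=\C[x_1,x_2,x_3]$ and denote its degree
$k$ part by $S_k$. The forms $g\in S_d$ that define a smooth plane curve make up
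an open set $U$. For $g\in U$, the partial derivatives of $g$ form a regular
sequence. The quotient of $S$ by them is the {\em jacobian ring} $R=R(g)$.

We regard a triple $v\in S^3$ as a vector field and write $v(g)=v\cdot\nabla g$.
Since the only syzygies of a regular sequence are the Koszul syzygies,
\begin{equation}
\label{eqn:koszul}
\text{if $v\in (S_k)^3$ with $k<d-1$, and $v(g)=0$, then $v=0$.}
\end{equation}
The cross product of two triples is denoted by $v\times v'$.

\section{The Vanishing Problem}
\label{sec:problem}

\subsection{Modified diagonals}

Let $X$ be a connected smooth projective surface and $o$ a $0$-cycle of degree
$1$ on it. Denote the diagonal embedding $X\to X^m$ by $\delta_m$. The
correspondence $p=\Delta_X-X\times o$ takes a point $x$ to $x-o$, and
$p_\ast o=0$. The $m$th {\em modified diagonal} is
\begin{equation}
\label{eqn:gamma}
\G^m(X,o) = p^{\otimes m}_\ast\,\delta_{m\ast}[X]
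=\sum_{\emptyset\neq I\subseteq\{1,\dots,m\}}(-1)^{m-|I|}\Delta_I
\in \CH_2(X^m),
\end{equation}
where $\Delta_I$ is the product of the small diagonal in the factors indexed by
$I$ with $o$ in each of the other factors. Its class modulo algebraic
equivalence does not depend on $o$.

\begin{lemma}
\label{lem:monotone}
Suppose that $\delta_{2\ast}o=o\times o$. If $\G^m(X,o)$ is rationally (resp.\
algebraically) equivalent to zero, then so is $\G^{m+1}(X,o)$.
\end{lemma}

\begin{proof}
The correspondence $q=p^{\otimes 2}\circ\delta_2$ kills $o$, so that $q\circ
p=q$. Hence $\id\otimes q$ takes $\G^m(X,o)$ to $\G^{m+1}(X,o)$.
\end{proof}

Now let $X$ be a smooth surface of degree $d$ in $\P^3$ and set $o_X=h^2/d$. The
restriction of the diagonal of $\P^3$ to $X\times X$ is $h\times h^2+h^2\times
h$. By the excess intersection formula it is also $d\,\delta_{2\ast}h$. Thus
$\delta_{2\ast}h=h\times o_X+o_X\times h$. Multiplying by $h$ on the first factor
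gives $\delta_{2\ast}o_X=o_X\times o_X$. By iterating these two identities we see
that, when $o=o_X$,
\begin{equation}
\label{eqn:small}
p^{\otimes j}_\ast\,\delta_{j\ast}(h^2)=0 \text{ for } j\ge 1,
\qquad
p^{\otimes j}_\ast\,\delta_{j\ast}(h)=0 \text{ for } j\ge 2.
\end{equation}

\begin{problem}
\label{prob:main}
For a very general surface $X$ of degree $d$ in $\P^3$, find the least $m$ for
which $\G^m(X,o_X)$ is rationally, or algebraically, equivalent to zero.
\end{problem}

\subsection{The upper bound}

As in \cite{voisin:k3} and \cite{fu}, the relation comes from collinear points.
We extract it with Newton's identities, in the manner of \cite{cvg}.

\begin{proposition}[{cf.\ Fu \cite{fu}}]
\label{prop:vanishing}
If $X$ is a smooth surface of degree $d\ge 4$ in $\P^3$, then
$\G^{d-1}(X,o_X)=0$.
\end{proposition}

\begin{proof}
By specialization \cite[\S20.3]{fulton} we may assume that $X$ is general. It
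then contains no line. For a smooth projective variety $V$, set
$$
\cA(V)=\bigoplus_{k\ge 0}\CH^{2k}(V\times X^k)_{\mathfrak S_k},
$$
where the subscript denotes coinvariants. The exterior product over $V$ makes
this a commutative $\Q$-algebra, contravariant in $V$. For a morphism $x:V\to X$,
let $[x]\in\cA(V)$ be its graph minus $V\times o_X$.

Let $\Gr$ be the grassmannian of lines in $\P^3$. The incidence variety
$I\subset \Gr\times X$ is finite and flat over $\Gr$. Let $P_j\in\cA(\Gr)$ be
the cycle obtained by applying $p^{\otimes j}\circ\delta_j$ to $I$ in the second
factor. Since $\Gr$ is cellular, $P_j$ is a sum, over the Schubert classes
$\sigma$, of the terms
$\sigma\times p^{\otimes j}_\ast\delta_{j\ast}(I_\ast\sigma^\vee)$, where
$\sigma^\vee$ is the dual Schubert class. If $\sigma$ has codimension $c\le 2$,
then $I_\ast\sigma^\vee$ is a multiple of $h^{2-c}$. So (\ref{eqn:small}) implies
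that only classes $\sigma$ of codimension $\ge 1$ occur in $P_1$, and that only
those of codimension $\ge 2$ occur in $P_j$ when $j\ge 2$.

Let $Z$ be the scheme of pairs $(y,\ell)$, where $y\in X$ and $\ell$ is a line
that meets $X$ with multiplicity $\ge 3$ at $y$. It is the divisor in $\P(T_X)$
cut out by the second fundamental form, so it has pure dimension $2$ and has
degree $2$ over $X$. It is also the zero scheme, in the restriction to $X$ of
the point-line flag variety of $\P^3$, of a section of a rank $2$ bundle that is
defined on the whole flag variety. Consequently, the pushforward to $X$ of
$\ell^\ast\sigma\cap[Z]$ is a multiple of $h^c$ for every
$\sigma\in\CH^c(\Gr)$.

By ordering the residual points of intersection and resolving singularities, we
obtain a smooth projective surface $Z'\to Z$, possibly disconnected, and
morphisms $x_1,\dots,x_{d-3}:Z'\to X$ such that
$\ell\cdot X=3y+x_1+\dots+x_{d-3}$. After repeating components, we may assume
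that $[Z']$ pushes forward to a positive multiple of $[Z]$. The pullback of
$P_j$ to $\cA(Z')$, which we also denote by $P_j$, is $3[y]^j+\sum_i[x_i]^j$.
Therefore
$$
\prod_{i=1}^{d-3}(1+t[x_i])
=(1+t[y])^{-3}\exp\Big(\sum_{j\ge 1}(-1)^{j-1}P_j\,t^j/j\Big).
$$
The coefficient of $t^{d-2}$ on the left is zero, and $\binom{-3}{d-2}\neq 0$.
Multiplying this coefficient by $[y]$, we find that $[y]^{d-1}$ is a linear
combination of monomials
$$
[y]^aP_{j_1}\cdots P_{j_r},\qquad a\ge 1,\quad r\ge 1,\quad
a+j_1+\dots+j_r=d-1.
$$

Now push forward along the projection $Z'\times X^{d-1}\to X^{d-1}$. The image
of $[y]^{d-1}$ is a positive multiple of the symmetric cycle
$\G^{d-1}(X,o_X)$. The image of one of the monomials above is a sum of exterior
products, each of which has a factor
$p^{\otimes a}_\ast\delta_{a\ast}(y_\ast\ell^\ast\sigma)$ with
$\sigma\in\CH^c(\Gr)$ and $c\ge 1$. This factor is a multiple of
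$p^{\otimes a}_\ast\delta_{a\ast}(h^c)$. The case $c=1$ arises only when
$r=j_1=1$, and then $a=d-2\ge 2$. So every such factor vanishes by
(\ref{eqn:small}).
\end{proof}

\section{Infinitesimal Invariants}
\label{sec:invariants}

The invariants in this section are the first-order version, due to Voisin
\cite{voisin:zero}, of Mumford's \cite{mumford} pullback of holomorphic forms
along a family of $0$-cycles. Proposition~\ref{prop:criterion} is a form of her
criterion \cite{voisin:infinitesimal} for detecting cycles modulo algebraic
equivalence.

Fix a smooth variety $B$, a point $b\in B$, and a subspace $T$ of the tangent
space $T_bB$. Script letters denote smooth families over $B$, and the
corresponding roman letters denote their fibers over $b$.

\subsection{Forms to first order}

For a smooth family $\cW\to B$, let $\Omega^1_{W,T}$ be the dual of the bundle on
$W$ of those tangent vectors to $\cW$ that project into $T$. It is an extension
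$$
0\to T^\ast\otimes\O_W\to\Omega^1_{W,T}\to\Omega^1_W\to 0
$$
whose class is the Kodaira--Spencer map $T\to H^1(W,T_W)$. Set
$$
\Omega^k_{W,T}=\Lambda^k\Omega^1_{W,T}
\quad\text{and}\quad
E^k(W)=H^0(W,\Omega^k_{W,T}).
$$
The graded algebra $E^\bullet(W)$ is contravariant for morphisms over $B$. For
the family $B\to B$, it is $\Lambda^\bullet T^\ast$.

\subsection{The action of a correspondence}

Suppose that $\cW\to B$ is smooth and projective with connected fibers of
dimension $r$, and that $\cV\to B$ is smooth. A cycle
$Z\in\CH^r(\cW\times\cV)$ has a class in
$H^r(\cW\times\cV,\Omega^r_{\cW\times\cV})$, which restricts to a class $[Z]$
in $H^r(W\times V,\Omega^r_{W\times V,T})$. Since $\Omega^1_{W\times V,T}$ is an
extension of the pullback of $\Omega^1_W$ by the pullback of $\Omega^1_{V,T}$,
there is a surjection
$$
\Omega^{k+r}_{W\times V,T}\to K_W\boxtimes\Omega^k_{V,T}.
$$
For $u\in E^k(W)$, define $Z^\ast u\in E^k(V)$ by applying this surjection to
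$u\cup[Z]$ and then applying the trace $H^r(W,K_W)\to\C$. The trace is
normalized to take the class of a point to $1$.

\begin{lemma}
\label{lem:action}
The element $Z^\ast u$ is additive in $Z$ and has the following properties.
\begin{enumerate}
\item Its formation commutes with pullback along morphisms $\cV'\to\cV$ over
$B$.
\item If $Z$ is supported on $\cW\times\cD$, where $\cD$ is a closed subset of
$\cV$ that contains no component of $V$, then $Z^\ast u=0$.
\item If $Z$ is the graph of a morphism $f:\cV\to\cW$ over $B$, then $Z^\ast
u=f^\ast u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each step of the construction is additive and commutes with pullback, which
gives (1). In (2), it follows from (1) that the section $Z^\ast u$ of the vector
bundle $\Omega^k_{V,T}$ vanishes on a dense open set. In (3), let
$t_1,\dots,t_r$ be local equations for the graph. They restrict to coordinates
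on the fibers over $\cV$. The class of the graph comes from the local cohomology
class with symbol $dt_1\wedge\dots\wedge dt_r/(t_1\cdots t_r)$, and the trace is
the residue in the $t_i$. So $Z^\ast u$ is obtained from $u$ by setting
$t_i=dt_i=0$.
\end{proof}

\subsection{Algebraically trivial cycles}

Let $\cY\to B$ be a smooth projective family of connected surfaces with
$H^0(Y,\Omega^1_Y)=0$, on which a finite abelian group acts over $B$. Suppose
that $\dim T=s\ge 1$. Then
$$
E^{s+2}(Y)=\Lambda^sT^\ast\otimes H^0(Y,K_Y).
$$
A subscript $\chi$ will denote the isotypic component for a character $\chi$ of
the group.

\begin{proposition}
\label{prop:criterion}
Suppose that the map
\begin{equation}
\label{eqn:ks}
T\otimes H^0(Y,K_Y)_\chi\to H^1(Y,\Omega^1_Y)
\end{equation}
induced by the Kodaira--Spencer map is injective. Let $\cC\to B$ be a smooth
projective family of connected curves with sections $\sigma_0$ and $\sigma_1$.
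Let $\cW$ be as above, let $\Xi\in\CH^r(\cW\times\cC\times\cY)$, and set
$$
Z=\sigma_1^\ast\Xi-\sigma_0^\ast\Xi\in\CH^r(\cW\times\cY).
$$
Then $(Z^\ast u)_\chi=0$ for all $u\in E^{s+2}(W)$.
\end{proposition}

\begin{proof}
The group acts on $E^{s+2}(C\times Y)$ through its action on $\cY$. Set
$\theta=(\Xi^\ast u)_\chi$. By Lemma~\ref{lem:action}(1),
$(Z^\ast u)_\chi=\sigma_1^\ast\theta-\sigma_0^\ast\theta$. Consider the exact
sequence
$$
0\to\Lambda^sT^\ast\otimes\Omega^2_{C\times Y}\to\Omega^{s+2}_{C\times Y,T}
\to\Lambda^{s-1}T^\ast\otimes K_{C\times Y}\to 0.
$$
A choice of generator of $\Lambda^sT^\ast$ identifies $\Lambda^{s-1}T^\ast$ with
$T$. The connecting homomorphism then becomes, up to sign, the map
$$
T\otimes H^0(K_C)\otimes H^0(K_Y)\to H^1(\Omega^2_{C\times Y})
$$
induced by the Kodaira--Spencer map of $\cC\times\cY$. Its K\"unneth component
in $H^0(K_C)\otimes H^1(\Omega^1_Y)$ is the identity on $H^0(K_C)$ tensored with
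the corresponding map for $\cY$. By hypothesis, this is injective on
$\chi$-components. So the image of $\theta$ in
$\Lambda^{s-1}T^\ast\otimes H^0(K_{C\times Y})$ is zero, and
$$
\theta\in\Lambda^sT^\ast\otimes H^0(\Omega^2_{C\times Y})
=\Lambda^sT^\ast\otimes H^0(K_Y).
$$
That is, $\theta$ is pulled back from $E^{s+2}(Y)$. Hence
$\sigma_1^\ast\theta=\sigma_0^\ast\theta$.
\end{proof}

\section{Jacobian Rings and Pfaffians}
\label{sec:pfaffians}

In this section and the next we assume that $d\ge 5$, so that $e\ge 1$.

\subsection{A Lefschetz property}

Call a pair $(g,A)\in U\times S_e$ {\em good} if the plane curve $Q$ defined by
$A$ is smooth and multiplication by $A$ is injective on $R(g)_{d-1}$.

\begin{lemma}
\label{lem:good}
For a general $g\in U$ there is an $A$ such that $(g,A)$ is good.
\end{lemma}

\begin{proof}
The dimension of $R(g)_k$ does not depend on $g\in U$, so both conditions are
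open in $U\times S_e$. It is enough to find one pair that satisfies the second.
We use the argument of Stanley \cite{stanley}. The jacobian ring of the Fermat
form is $S/(x_1^{d-1},x_2^{d-1},x_3^{d-1})$, which is the cohomology ring of the
variety $(\P^{d-2})^3$ of dimension $3d-6$. Since $(3d-6)-2(d-1)=e$, the hard
Lefschetz theorem says that multiplication by $(x_1+x_2+x_3)^e$ is injective on
$R_{d-1}$.
\end{proof}

\subsection{An Ulrich bundle}

Fix a good pair $(g,A)$. Since $\nabla g$ has no zeros on $\P^2$, the sheaf
$$
\cF=\ker\big\{\nabla g:\O_Q(e+1)^3\to\O_Q(2e+4)\big\}
$$
is a vector bundle of rank $2$ on $Q$, with determinant $\O_Q(e-1)$. Recall that
$H^0(\O_Q(k))=(S/A)_k$.

\begin{lemma}
\label{lem:ulrich}
The groups $H^0(\cF(-1))$ and $H^1(\cF(-1))$ vanish.
\end{lemma}

\begin{proof}
A section of $\cF(-1)$ is represented by a triple $v\in(S_e)^3$ with $v(g)=AG$
for some $G\in S_{d-1}$. Since the pair is good, $G$ vanishes in $R$. That is,
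$G=c(g)$ for a constant vector $c$. Then $v=Ac$ by (\ref{eqn:koszul}), so the
section is zero. The bundle $\cF(-1)$ has degree $e(e-3)=\deg K_Q$ and rank $2$.
Its Euler characteristic is therefore zero, and $H^1$ vanishes too.
\end{proof}

A vector bundle of rank $\rho$ with this vanishing property on a plane curve of
degree $e$ is called an {\em Ulrich bundle}. As a sheaf on $\P^2$, it is the
cokernel of an injection $\O(-1)^{\rho e}\to\O^{\rho e}$; see
\cite[\S1]{beauville} or \cite[Prop.~2.1]{eisenbud-schreyer}. So $\cF$ is
globally generated, $H^0(\cF)$ has a basis $s_1,\dots,s_{2e}$, and there is a
$2e\times 2e$ matrix $M$ of linear forms with
\begin{equation}
\label{eqn:relations}
\det M\neq 0
\quad\text{and}\quad
\sum_j M_{ij}s_j=0\ \text{ for all } i.
\end{equation}
Lift $s_i$ to a triple $v_i\in(S_{e+1})^3$, and define $G_i\in S_d$ by
\begin{equation}
\label{eqn:G}
v_i(g)=AG_i.
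\end{equation}

\begin{lemma}
\label{lem:independent}
The images of $G_1,\dots,G_{2e}$ in $R_d$ are linearly independent.
\end{lemma}

\begin{proof}
If $\sum c_iG_i=L(g)$ with $L\in(S_1)^3$, then $\sum c_iv_i=AL$ by
(\ref{eqn:koszul}). Thus $\sum c_is_i=0$.
\end{proof}

\subsection{A skew matrix}

Along $Q$, the vectors $v_i$ and $v_j$ are both orthogonal to $\nabla g$, so
their cross product is a multiple of $\nabla g$. Comparing degrees, we see that
there are unique forms $\lambda_{ij}\in S_{e-1}$ with
\begin{equation}
\label{eqn:lambda}
v_i\times v_j\equiv\lambda_{ij}\nabla g \pmod A.
\end{equation}
In other words, $\lambda_{ij}$ is the section $s_i\wedge s_j$ of
$\det\cF\cong\O_Q(e-1)$. The matrix $\lambda=(\lambda_{ij})$ is skew symmetric.

\begin{proposition}
\label{prop:pfaffian}
The Pfaffian of $\lambda$ is a non-zero polynomial.
\end{proposition}

\begin{proof}
By (\ref{eqn:relations}), the entries of $M\lambda$ vanish on $Q$. They have
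degree $e$, so $M\lambda=AN$ for a constant matrix $N$. Suppose that $Nc=0$,
where $c\in\C^{2e}$. Then $\lambda c=0$, as $\det M\neq 0$. So the section
$\sum c_ks_k$ has zero wedge product with every $s_j$. Since the $s_j$ generate
the rank $2$ bundle $\cF$, this section vanishes, and $c=0$. Thus $N$ is
invertible and $\det\lambda\neq 0$.
\end{proof}

\begin{remark}
This is the mechanism behind Beauville's correspondence \cite{beauville} between
rank $2$ bundles on a plane curve and Pfaffian representations of its equation.
\end{remark}

\section{A Non-degenerate Two-Form}
\label{sec:form}

\subsection{Cyclic surfaces}

Let $\cY\to U$ be the family of smooth surfaces $w^d=g(x_1,x_2,x_3)$ in $\P^3$.
We work in the chart $w=1$, where the fiber $Y$ over $g$ is given by $g=1$. The
group $\mu_d$ acts on $\cY$ by scalar multiplication on the $x_i$.

Let $\w_0$ be the $2$-form on $Y$ determined by
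$dg\wedge\w_0=dx_1\wedge dx_2\wedge dx_3$. Equivalently,
\begin{equation}
\label{eqn:cross}
u\times u'=\w_0(u,u')\nabla g
\end{equation}
for all vectors $u,u'$ tangent to $Y$. The holomorphic $2$-forms on the
projective surface $Y$ are the $P\w_0$, where $P\in S$ has degree $\le e$. As
$e<d$, the spaces $S_k\w_0$ with $0\le k\le e$ are the isotypic components for
$\mu_d$. Let $\chi$ be the character of $\w_0$, so that
$H^0(Y,K_Y)_\chi=\C\,\w_0$.

Fix a good pair $(g,A)$. We apply Section~\ref{sec:invariants} with $b=g$ and
with $T\subset S_d$ the span of $G_1,\dots,G_{2e}$. When $G_i$ is viewed as a
tangent vector we write it as $\partial/\partial t_i$, and we denote the dual
basis of $T^\ast$ by $dt_1,\dots,dt_{2e}$.

\begin{lemma}
\label{lem:injective}
The map (\ref{eqn:ks}) is injective.
\end{lemma}

\begin{proof}
The jacobian ring of $Y$ is $R\otimes\C[w]/(w^{d-1})$. By the theorem of
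Griffiths and Carlson--Griffiths \cite[Ch.~6]{voisin:book}, its parts of degrees
$e$ and $d+e$ are $H^0(K_Y)$ and the primitive part of $H^1(\Omega^1_Y)$, and the
action of the Kodaira--Spencer class of $G$ is a non-zero constant times
multiplication by $G$. The form $\w_0$ corresponds to $w^e$. Since $e\le d-2$,
the result follows from Lemma~\ref{lem:independent}.
\end{proof}

\subsection{The extension of $A\w_0$}

The components of $v_i/A$ are homogeneous of degree $1$. So $v_i/A$ is a
meromorphic vector field on $\P^3$, holomorphic where $A\neq 0$. By
(\ref{eqn:G}), the vector field
$$
\eta_i=\frac{\partial}{\partial t_i}-\frac{v_i}{A}
$$
is tangent to $\cY$ along $Y$. Let $\alpha$ be the meromorphic section of
$\Omega^2_{Y,T}$ that restricts to $A\w_0$ on $Y$ and whose contraction with each
$\eta_i$ is zero. Set
\begin{equation}
\label{eqn:wtilde}
\wtilde=\alpha-\sum_{i<j}\frac{\lambda_{ij}}{A}\,dt_i\wedge dt_j.
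\end{equation}

\begin{proposition}
\label{prop:holomorphic}
The section $\wtilde$ is holomorphic on $Y$. That is, $\wtilde\in E^2(Y)$.
\end{proposition}

\begin{proof}
In homogeneous coordinates, $\lambda_{ij}/A$ is the function $w\lambda_{ij}/A$.
So both terms of (\ref{eqn:wtilde}) are holomorphic where $A\neq 0$. The subset
$A=w=0$ of $Y$ is finite, because $g$ is irreducible of degree $>e$. By Hartogs'
theorem, it suffices to work in the chart $w=1$.

Locally, choose holomorphic vector fields $n_i$ on $\C^3$ with $n_i(g)=G_i$. The
vector fields $\xi_i=\partial/\partial t_i-n_i$, together with the vector fields
tangent to $Y$, span the dual of $\Omega^1_{Y,T}$. We have
$$
\xi_i=\eta_i+u_i/A,\qquad\text{where } u_i=v_i-An_i
$$
is holomorphic and tangent to $Y$. If $u$ is a holomorphic vector field tangent
to $Y$, then $\wtilde(\xi_i,u)=\w_0(u_i,u)$ is holomorphic. It remains to
consider
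$$
\wtilde(\xi_i,\xi_j)=\frac{\w_0(u_i,u_j)-\lambda_{ij}}{A}.
$$
By (\ref{eqn:cross}) and (\ref{eqn:lambda}),
$$
\w_0(u_i,u_j)\nabla g=u_i\times u_j\equiv v_i\times v_j
\equiv\lambda_{ij}\nabla g\pmod A.
$$
Since $\nabla g$ does not vanish, the numerator is divisible by $A$.
\end{proof}

The bundle $\Omega^1_{Y,T}$ has rank $2e+2$. The next result says that
$\wtilde$ is generically non-degenerate, and that it stays so when a $2$-form
from the base is subtracted from it.

\begin{proposition}
\label{prop:top}
For every $\gamma\in\Lambda^2T^\ast$, the $\chi$-component of
$(\wtilde-\gamma)^{e+1}\in E^{2e+2}(Y)$ is non-zero.
\end{proposition}

\begin{proof}
Identify $\gamma$ with a constant skew matrix. Since $\alpha^2=0$ and $\dim
T=2e$,
$$
(\wtilde-\gamma)^{e+1}
=(-1)^e(e+1)!\ dt_1\wedge\dots\wedge dt_{2e}\otimes
\Pf(\lambda/A+\gamma)\,A\w_0.
$$
Expand the Pfaffian. The part of $A\Pf(\lambda/A+\gamma)$ that has degree $k$ in
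the entries of $\gamma$ is a homogeneous rational function of degree $k$ in the
$x_i$, where $0\le k\le e$. These degrees are distinct mod $d$, so the
$\chi$-component comes from the term with $k=0$. This term is
$\Pf(\lambda)/A^{e-1}$. It is non-zero by Proposition~\ref{prop:pfaffian}, and,
being homogeneous, it does not vanish identically on the surface $g=1$.
\end{proof}

\section{Solution of the Vanishing Problem}
\label{sec:solution}

\begin{theorem}
\label{thm:nonvanishing}
Let $X$ be a very general surface of degree $d\ge 4$ in $\P^3$, and let $o$ be
any $0$-cycle of degree $1$ on it. Then there is no curve $D\subset X$ such that
$\G^{d-2}(X,o)$ is algebraically equivalent to a cycle supported on
$X^{d-3}\times D$.
\end{theorem}

\begin{proof}
When $d=4$, the correspondence $\G^2(X,o)$ acts as the identity on
$H^0(X,K_X)\neq 0$, whereas a cycle supported on $X\times D$ acts as zero. So
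assume that $d\ge 5$.

Suppose that the assertion is false. Then such a curve and such an equivalence
exist on the geometric generic surface of degree $d$. By specialization
\cite[\S20.3]{fulton}, they exist on the geometric generic fiber of $\cY\to U$.
Since the choice of $o$ does not matter modulo algebraic equivalence, we may
take $o$ to be a point. We now spread these data out. After replacing $U$ by a
suitable variety $B$ that is \'etale over it, we obtain a section $o$ of
$\cY\to B$ and a relation
\begin{equation}
\label{eqn:spread}
\G=\sigma_1^\ast\Xi-\sigma_0^\ast\Xi+Z'
\in\CH^{2e+2}(\cY^{e+1}\times\cY).
\end{equation}
Here $\G$ is the relative modified diagonal of order $e+2=d-2$ based at $o$; the
sections $\sigma_i$ and the cycle $\Xi$ are as in
Proposition~\ref{prop:criterion}, with $\cW=\cY^{e+1}$; and $Z'$ is supported on
$\cY^{e+1}\times\cD$, where $\cD$ is a divisor in $\cY$ that contains no fiber.

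The image of $B$ is open in $U$. By Lemma~\ref{lem:good}, we can choose $b\in B$
whose image $g$ belongs to a good pair $(g,A)$. Identify $T_bB$ with $S_d$, and
let $T$, $\chi$ and $\wtilde$ be as in Section~\ref{sec:form}. Let
$$
u=\operatorname{pr}_1^\ast\wtilde\wedge\dots\wedge
\operatorname{pr}_{e+1}^\ast\wtilde\in E^{2e+2}(Y^{e+1}).
$$
We apply both sides of (\ref{eqn:spread}) to $u$.

By Lemma~\ref{lem:action}(2), $Z'$ kills $u$. By Lemma~\ref{lem:injective},
Proposition~\ref{prop:criterion} applies to the other two terms on the right.
Hence $(\G^\ast u)_\chi=0$.

On the other hand, expand $\G$ as in (\ref{eqn:gamma}). If $e+2\notin I$, then
$\Delta_I$ is supported on $\cY^{e+1}\times o$, and so kills $u$. If
$I=J\cup\{e+2\}$ with $J\subseteq\{1,\dots,e+1\}$, then $\Delta_I$ is the graph of
the morphism $\cY\to\cY^{e+1}$ whose $j$th component is the identity when $j\in
J$ and is $o$ otherwise. Set $\gamma=o^\ast\wtilde\in\Lambda^2T^\ast$. By
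Lemma~\ref{lem:action}(3),
$$
\G^\ast u=\sum_J\wtilde^{|J|}\wedge(-\gamma)^{e+1-|J|}=(\wtilde-\gamma)^{e+1}.
$$
The $\chi$-component of this is non-zero by Proposition~\ref{prop:top}, a
contradiction.
\end{proof}

We can now answer Problem~\ref{prob:main}.

\begin{theorem}
\label{thm:main}
If $X$ is a very general surface of degree $d\ge 4$ in $\P^3$ and $m\ge 1$, then
the following are equivalent:
\begin{enumerate}
\item $m\ge d-1$;
\item $\G^m(X,o_X)=0$ in $\CH_2(X^m)$;
\item $\G^m(X,o)\sim 0$ for some $0$-cycle $o$ of degree $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:vanishing} and Lemma~\ref{lem:monotone} show that (1)
implies (2), which trivially implies (3). If (3) holds, then
$\G^m(X,o_X)\sim 0$. If also $m\le d-2$, then $\G^{d-2}(X,o_X)\sim 0$ by
Lemma~\ref{lem:monotone}, which contradicts Theorem~\ref{thm:nonvanishing}.
\end{proof}

\section{Consequences}

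\subsection{Zero-cycles and Griffiths groups}

Every $0$-cycle of degree $0$ has a vanishing exterior power, by a theorem of
Voevodsky \cite{voevodsky} and Voisin \cite{voisin:remarks}. For the cycles
$x-o_X$ we obtain the exact exponent.

\begin{corollary}
Let $X$ be a very general surface of degree $d\ge 4$ in $\P^3$. Then
$(x-o_X)^{\times(d-2)}=0$ for all $x\in X$. For every $0$-cycle $o$ of degree
$1$, we have $(x-o)^{\times(d-3)}\neq 0$ for very general $x\in X$.
\end{corollary}

\begin{proof}
As a correspondence from the last factor, $\G^m(X,o)$ takes $x$ to
$(x-o)^{\times(m-1)}$. The first assertion thus follows from
Proposition~\ref{prop:vanishing}. The points $x$ with $(x-o)^{\times(d-3)}=0$
form a countable union of closed subsets of $X$. If this union were all of $X$,
then, by Bloch and Srinivas \cite{bloch-srinivas}, $\G^{d-2}(X,o)$ would be
rationally equivalent to a cycle supported on $X^{d-3}\times D$ for some curve
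$D$. Theorem~\ref{thm:nonvanishing} rules this out.
\end{proof}

\begin{corollary}
If $X$ is a very general surface of degree $d$ in $\P^3$ and $3\le m\le d-2$,
then $\G^m(X,o)$ is homologically trivial and has infinite order in the
Griffiths group of $2$-cycles on $X^m$.
\end{corollary}

\begin{proof}
The correspondence $p^\ast$ kills $H^0(X)$, and $H^1(X)=0$. So $\G^m(X,o)$
pairs trivially with all cohomology classes of degree $<2m$, and in particular
with $H^4(X^m)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The case $m=3$ shows that the Beauville--Voisin relation $\G^3(X,o)=0$ fails, for
every $o$, on very general surfaces of all degrees $d\ge 5$. This relation
expresses the multiplicativity of the Chow--K\"unneth decomposition defined by
$o$. The examples in \cite{flv} of surfaces in $\P^3$ without a multiplicative
decomposition have degree $\ge 7$.
\end{remark}

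\subsection{Higher dimensions}
\label{sec:higher}

Theorem~\ref{thm:main} and the theorem of Voisin on plane curves say that, modulo
algebraic equivalence, the first modified diagonal to vanish on a very general
hypersurface of dimension $n\le 2$ and degree $d\ge 4$ is $\G^{d+1-n}$. We do not
know whether the same is true when $n\ge 3$ and $d$ is large. The argument given
here does not extend as it stands. The analogue of $\cF$ is a bundle of rank $n$
on a hypersurface of degree $a=d-n-2$ in $\P^n$. Its first Chern class is
$(n-1)a-1$ times the hyperplane class, whereas for an Ulrich bundle the
coefficient would be $n(a-1)/2$. These agree only when $n=2$.

\end{document}
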